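\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\re}{Re}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\ddc}{i\partial\bar\partial}
\newcommand{\lap}{\partial_t\partial_{\bar t}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title[Smooth limits of K\"ahler manifolds with nef canonical bundle]
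{Smooth limits of compact K\"ahler manifolds\\ with nef canonical bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi\colon X\to S$ be a proper holomorphic submersion with connected base
and fibers. We prove that if one fiber is K\"ahler with nef canonical bundle,
then every fiber lies in Fujiki's class $\cC$. With no assumption on the
canonical bundle, we prove that a family over the disc with one K\"ahler fiber
has at most countably many non-K\"ahler fibers, and that each fiber carries a
closed positive $(1,1)$-current of positive volume.
\end{abstract}

\maketitle

\section{Introduction}

Consider a proper holomorphic submersion $\pi\colon X\to\Delta$ over the unit
disc, with connected fibers $X_t$ of dimension $n$. The parameters with K\"ahler
fiber form an open set \cite{KS60}, which need not be closed \cite{Hir62}. The
limit fibers are expected to lie in \emph{Fujiki's class $\cC$}, the class of
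compact complex manifolds having a K\"ahler bimeromorphic model.

\begin{conjecture}[{see \cite{SV24,Li26}}]\label{conj}
If $X_t$ is K\"ahler for all $t\ne0$, then $X_0\in\cC$.
\end{conjecture}

Demailly and P\u{a}un \cite[Conjecture 5.1]{DP04} also conjectured that a single
K\"ahler fiber forces the very general fiber to be K\"ahler.

For projective fibers, Conjecture~\ref{conj} was proved by Popovici
\cite{Pop13} under a hypothesis on $X_0$, and in general by Rao \cite{Rao24}
and Li \cite{Li24}. When $\pi$ is a K\"ahler morphism near some nonzero
parameter, Li \cite{Li24} constructed a closed positive current of positive
volume on $X_0$.

Li \cite{Li26} then proved the conjecture for fibers with vanishing real first
Chern class. Liu and Shen \cite[Theorem 1]{LS26b} showed that one K\"ahler fiber
with $c_1=0$ suffices, over any connected base. Both proofs depend on the
Beauville--Bogomolov decomposition and the global Torelli theorem. Liu and Shen
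also proved that a family over a disc with one K\"ahler fiber has countably many
non-K\"ahler fibers, provided that all fibers are known to lie in $\cC$
\cite[Theorem 2]{LS26b}.

Here we replace the condition $c_1=0$ by nefness of the canonical bundle.

\begin{theorem}\label{thm:main}
Let $\pi\colon X\to S$ be a proper holomorphic submersion with connected fibers
over a connected complex manifold. Suppose that one fiber is K\"ahler and has
nef canonical bundle. Then every fiber belongs to Fujiki's class $\cC$.
\end{theorem}

The conclusion cannot be strengthened to K\"ahlerness, even when $c_1=0$
\cite{Li26b}. Most of the proof applies to arbitrary K\"ahler fibers and gives
our second result.

\begin{theorem}\label{thm:general}
Let $\pi\colon X\to\Delta$ be a proper holomorphic submersion with connected
fibers, one of which is K\"ahler.
\begin{enumerate}[label=\textup{(\roman*)}]
\item All but countably many fibers are K\"ahler.
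\item The degree two Hodge decomposition of the K\"ahler fibers extends to a
smooth splitting of the flat cohomology bundle over $\Delta$.
\item Every $s\in\Delta$ is a limit of parameters whose fibers carry K\"ahler
forms of volume one and uniformly bounded mass. In particular, $X_s$ carries a
closed positive $(1,1)$-current $T$ with $\int_{X_s}T_{\mathrm{ac}}^n>0$.
\end{enumerate}
\end{theorem}

Part (i) proves the above assertion of Demailly and P\u{a}un over a disc. We do
not prove Conjecture~\ref{conj} in full. Part (iii) reduces it to Boucksom's
conjecture \cite{Bou02} that a manifold with such a current lies in $\cC$. Li
\cite{Li24} obtained this reduction under the K\"ahler morphism hypothesis,
which excludes twistor families, for example. Boucksom's conjecture holds for
manifolds with the bounded mass property \cite{BGL}, but not every manifold has
that property \cite{XZ26}.

The proof has three steps. We first show that a very general fiber is K\"ahler
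if nearby fibers have K\"ahler classes of bounded mass whose volumes on
subvarieties stay away from zero. The mass concentration of \cite{DP04} gives a
potential with a pole along the diagonal. Its slices form a compact set of
functions with analytic Lelong level sets, and we use them to glue potentials
supplied by induction on these level sets.

Next we produce such classes. The main observation is that the least mass of a
K\"ahler class, suitably normalized, is a supersolution of a linear elliptic
equation on the base. It therefore cannot blow up like a power of the distance
to a point. A degeneration of the Hodge structure would force exactly this
behavior. Once the Hodge structure extends, we transport a K\"ahler class as in
\cite{Li26}.

Finally, nefness of the canonical bundle gives noncollapsed metrics with bounded
diameter and Ricci curvature bounded below. Their limit is a complex space, by
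a recent preprint of Dai and Liu \cite{DL26}, which is not needed for
Theorem~\ref{thm:general}. We show that this space has a K\"ahler model and that
the limit fiber maps meromorphically onto it. This follows the bounded energy
strategy of \cite{LS26a,Li26}, with the limit space in place of a hyperk\"ahler
comparison manifold.

\section{Preliminaries}

\subsection{Families and masses}

A \emph{family} is a proper holomorphic submersion with connected fibers. We
assume $n\ge2$, since curves are K\"ahler. Over a disc we identify all fibers
with one smooth manifold $M$. We fix a smooth family of Gauduchon forms $h_t$
(see \cite[\S1.2]{LS26b}), and often write $h$ for $h_t$. The \emph{mass} of a
closed $(1,1)$-current $T$ on $X_t$ is $\int T\wedge h^{n-1}$. On a K\"ahler
fiber it depends only on the class $\alpha$ of $T$, and we denote it by
$m(\alpha)$. Pairing with fixed closed forms gives
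\begin{equation}\label{eq:norm}
|\alpha|\le C\,m(\alpha)
\end{equation}
for K\"ahler classes, locally uniformly on $\Delta$.

In relative holomorphic charts, the usual estimates for plurisubharmonic (psh)
functions are uniform in the parameter. Thus if $t_i\to s$ and $\theta_i$ are
uniformly bounded forms on $X_{t_i}$, the $\theta_i$-psh functions $v$ with
$\sup v=0$ are relatively compact in $L^1$. They also satisfy Skoda's estimate
\begin{equation}\label{eq:skoda}
\int e^{-av}h^n\le C
\end{equation}
with $a>0$ and $C$ independent of $i$ and $v$.

\begin{lemma}\label{lem:rep}
Let $t_i\to s$, and let $\alpha_i$ be K\"ahler classes of bounded mass on
$X_{t_i}$. Along a subsequence, they have smoothly convergent closed real
$(1,1)$-representatives.
\end{lemma}

\begin{proof}
On a finite cover by relative coordinate balls, a K\"ahler form
$\omega\in\alpha_i$ has potentials $v_j$ that are uniformly bounded in $L^1$.
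The differences $v_k-v_j$ are pluriharmonic, so they are locally bounded with
all derivatives. For a partition of unity $(\chi_j)$, the form
$\omega-\ddc\sum\chi_jv_j$ equals $\ddc\sum_j\chi_j(v_k-v_j)$ on the $k$-th
ball. It is therefore bounded in $C^\infty$.
\end{proof}

We also use the phase estimate of Rao and Li.

\begin{lemma}[{\cite[Lemma 4.1]{Li24}; see also \cite{Rao24}}]\label{lem:phase}
If $B$ is smooth near $0\in\C$, $N\ge0$ is an integer, and
$\re(t^{-N}B(t))\ge0$ for $t\ne0$, then $B(t)=O(|t|^N)$.
\end{lemma}

\subsection{K\"ahler cones and K\"ahler currents}

\begin{theorem}[{\cite[Theorems 0.7, 0.1 and Proposition 3.3]{DP04}}]
\label{thm:DP}
Let $Y$ be a compact complex manifold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $Y\in\cC$ if and only if $Y$ carries a K\"ahler current.
\item If $Y$ is K\"ahler, a nef class with positive top self-intersection on
every irreducible analytic subset is K\"ahler.
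\item If the class of a smooth closed real $(1,1)$-form $\theta$ is K\"ahler on
each irreducible component of an analytic set $Z$, then $\theta+\ddc f>0$ near
$Z$ for some smooth function $f$ on $Y$.
\end{enumerate}
\end{theorem}

\emph{Transport} will mean parallel transport for the $(1,1)$-projection
$\nabla^{1,1}$ of the Gauss--Manin connection.

\begin{theorem}[{\cite[Theorem 0.9 and its proof]{DP04}}]\label{thm:transport}
Let $U\subset\Delta$ be a connected open set with K\"ahler fibers. There is a
countable set $E\subset U$ such that transport along paths in $U\setminus E$
preserves the K\"ahler cones, and every effective cycle in a fiber over
$U\setminus E$ is homologous to an effective cycle in each fiber over $U$.
\end{theorem}

By a \emph{resolution} of a compact complex space $Z$ we mean a modification
$\mu\colon W\to Z$ with $W$ smooth and with an effective divisor $R$ such that
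$-R$ is $\mu$-ample. Suppose that a closed current $T$ on $W$ dominates the
pullback of a Hermitian form on $Z$. Then $T+\varepsilon\,\ddc\log|s_R|^2$ is a
K\"ahler current, for a suitable metric on $\cO(R)$ and small $\varepsilon>0$.

\subsection{Envelopes, extension of maps, and limit spaces}

Let $\Theta$ be a smooth closed form in a nef and big class on a compact
K\"ahler $N$-fold, and let $v$ be the largest nonpositive $\Theta$-psh function.
By \cite[Theorem 2.6]{DDL18} and \cite[Theorem 4.1]{Bou02},
\begin{equation}\label{eq:envelope}
\int\Theta^N\le\int_{\{v=0\}}|\Theta^N|.
\end{equation}

\begin{theorem}[{\cite[Theorem 1]{Siu75}}]\label{thm:Siu}
Let $A$ be a nowhere dense analytic subset of a complex manifold $W$, and let
$G$ be an open set meeting every codimension one component of $A$. Every
meromorphic map from $(W\setminus A)\cup G$ to a compact K\"ahler manifold
extends meromorphically to $W$.
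\end{theorem}

We use the results of Dai and Liu on local holomorphic functions and on limit
spaces in the following form. No polarization is assumed.

\begin{theorem}[\cite{DL26}]\label{thm:DL}
Let $(X_i,\omega_i)$ be compact K\"ahler $n$-folds with
$\Ric\omega_i\ge-\omega_i$, bounded diameters, and volumes bounded away from
zero. A subsequence converges in the Gromov--Hausdorff sense to a compact normal
complex space $Y$ of dimension $n$. Each point of $Y$ is the center of a ball
admitting a holomorphic map to some $\C^N$, with discrete fibers, which is a
subsequential uniform limit of holomorphic maps on the corresponding balls of
$X_i$.
\end{theorem}

\section{A K\"ahler criterion for very general fibers}

\subsection{A pole along the diagonal}

The next lemma is a version of the mass concentration in \cite[\S2]{DP04} that
needs no K\"ahler metric on the limit.

\begin{lemma}\label{lem:pole}
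Let $W_i$ be K\"ahler fibers of a family of $p$-folds, converging to a fiber
$W$. Let $\theta_i$ be closed forms in nef classes on $W_i$ converging smoothly
to $\theta$, with $\int_W\theta^p>0$. Put
$\Theta=\mathrm{pr}_1^*\theta+\mathrm{pr}_2^*\theta$, and let $d$ be a
Riemannian distance on $W$. Then there are $\delta>0$ and a $\Theta$-psh
function $\Psi$ on $W\times W$ with $\Psi(x,y)\le\delta\log d(x,y)+C$.
\end{lemma}

\begin{proof}
Blow up the diagonal of $W\times W\times\{0\}$ in $W\times W\times\C$. Let
$\rho$ be the logarithm of the norm of the canonical section of the exceptional
divisor, for any smooth metric. Its restriction to the fiber over
$\varepsilon\in(0,1]$ is a smooth function
\[
\rho_\varepsilon=\log\bigl(d(x,y)+\varepsilon\bigr)+O(1)
\]
on $W\times W$. The forms $\ddc\rho_\varepsilon$ are restrictions of one smooth
form on the blow-up, and these fibers have bounded volume there. Hence, for
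$\delta\le1$,
\[
\int_{\{d<r\}}\bigl|(\Theta+\delta\,\ddc\rho_\varepsilon)^{2p}\bigr|
\le\int_{\{d<r\}}|\Theta^{2p}|+C\delta,
\]
with $C$ independent of $\varepsilon$ and $r$. Fix $r$ and $\delta$ so that the
right side is less than $\int\Theta^{2p}$.

For fixed $\varepsilon$, regard $\rho_\varepsilon$ as a function on
$W_i\times W_i$, and define $\Theta_i$ from $\theta_i$. Let $u$ be the largest
$\Theta_i$-psh function below $\delta\rho_\varepsilon$. Apply
\eqref{eq:envelope} to $\Theta_i+\delta\,\ddc\rho_\varepsilon$. For large $i$ it
shows that the set $\{u=\delta\rho_\varepsilon\}$ is not contained in $\{d<r\}$.
So $\sup u$ is bounded independently of $i$ and $\varepsilon$. Take for $\Psi$
an $L^1$ limit, first as $i\to\infty$ and then as $\varepsilon\to0$.
\end{proof}

\subsection{Gluing by slices}

\begin{lemma}\label{lem:glue}
Let $W$, $\theta$ and $\Psi$ be as in the conclusion of Lemma~\ref{lem:pole},
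and let $\gamma\ge0$ be a smooth $(1,1)$-form on $W$. Suppose that for every
proper analytic subset $K\subset W$ there are a smooth function $f$ on $W$ and
$c>0$ with $\theta+\ddc f\ge c\gamma$ near $K$. Then
$\theta+\ddc\phi\ge c'\gamma$ on $W$ for some quasi-psh function $\phi$ and some
$c'>0$.
\end{lemma}

\begin{proof}
Fix a smooth probability volume form $\nu_0$. Let $\cP\subset L^1(W)$ be the
compact set of $\theta$-psh functions of $\nu_0$-mean zero. For $\psi\in\cP$,
let $K_\psi$ be the set where the Lelong number of $\psi$ is at least $\delta$.
It is a proper analytic subset by \cite{Siu74}. Lelong numbers are upper
semicontinuous on $\cP\times W$. Hence we find a finite open cover $(\cU_j)$ of
$\cP$, open sets $O_j\subset W$, smooth functions $f_j$ and $c>0$ such that
\[
K_\psi\subset O_j\quad(\psi\in\cU_j),\qquad
\theta+\ddc f_j\ge c\gamma\quad\text{near }\overline{O_j}.
\]

Integrals against smooth probability volume forms separate the points of $\cP$.
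By compactness there are such forms $\nu_1,\dots,\nu_k$ and $r>0$ with the
following property. Writing $L(\psi)=(\int\psi\,\nu_l)_{1\le l\le k}$, every set
$\{\psi'\in\cP:|L(\psi')-L(\psi)|<2r\}$ with $\psi\in\cP$ lies in some $\cU_j$.
Choose a finite $r$-dense subset $\{L_a\}$ of $L(\cP)$, and corresponding
indices $j(a)$.

The functions $u_l(x)=\int\Psi(x,\cdot)\,\nu_l$, $0\le l\le k$, are
$\theta$-psh and have a common polar set. Outside it, the slice
$\psi_x=\Psi(x,\cdot)-u_0(x)$ belongs to $\cP$, and
\[
x\in K_{\psi_x},\qquad L(\psi_x)=\bigl(u_l(x)-u_0(x)\bigr)_{1\le l\le k}.
\]
Choose $b$ with $3br^2>2\max_j\sup|f_j|$, and put
\[
\phi_a(x)=\frac{1-\varepsilon}{k+1}\sum_{l=0}^ku_l(x)
+\varepsilon b\bigl(2L(\psi_x)\cdot L_a-|L_a|^2\bigr)
+\varepsilon f_{j(a)}(x).
\]
For small $\varepsilon>0$, the function $\phi_a-\varepsilon f_{j(a)}$ is a
constant plus a combination of the $u_l$ with positive coefficients of sum
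$1-\varepsilon$. Therefore
\begin{equation}\label{eq:piece}
\theta+\ddc\phi_a\ge\varepsilon c\gamma
\quad\text{near }\overline{O_{j(a)}}.
\end{equation}

Set $\phi=\max_a\phi_a$. An index $a$ attaining the maximum at a nonpolar point
$x$ also maximizes $f_{j(a)}(x)-b|L(\psi_x)-L_a|^2$. By the choice of $b$ this
forces $|L(\psi_x)-L_a|<2r$, and so $x\in K_{\psi_x}\subset O_{j(a)}$. Thus near
any point $x_0$, the function $\phi$ is the maximum of those $\phi_a$ for which
$x_0\in\overline{O_{j(a)}}$. The lemma follows from \eqref{eq:piece}.
\end{proof}

\subsection{Induction on subvarieties}

The following standard consequence of countability is close to an argument in
\cite{LS26b}.

\begin{lemma}\label{lem:spread}
For any family $X\to\Delta$ there is a countable set $\Sigma\subset\Delta$ with
the following property. If $s\notin\Sigma$ and $Z\subset X_s$ is an irreducible
analytic set, then there are a disc $D\ni s$, a family $W\to D$ and a map
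$\mu\colon W\to X$ over $D$ such that $\mu(W_s)=Z$ and each $W_t\to\mu(W_t)$ is
a resolution.
\end{lemma}

\begin{proof}
The relative Douady space is second countable \cite{Fuj79}. Over an irreducible
component $B$, resolve the reduced universal family by blow-ups. Outside a
nowhere dense analytic subset $B'$, the space $B$ is smooth, the resolved family
is smooth over $B$ and resolves each reduced fiber, and $B\to\Delta$ is either
constant or a submersion. Repeat this with the components of $B'$, and continue.
We obtain countably many strata. Let $\Sigma$ be the set of values of the
constant maps. Local sections of the other strata give the required families.
\end{proof}

\begin{proposition}\label{prop:criterion}
Let $s\notin\Sigma$, let $t_i\to s$, and let $\alpha_i$ be K\"ahler classes of
bounded mass on $X_{t_i}$. Suppose that $\liminf_i\int_z\alpha_i^p>0$ whenever
$z\in H_{2p}(M,\R)$, $p\ge1$, is the class of a nonzero effective cycle in
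$X_{t_i}$ for all large $i$. Then $X_s$ is K\"ahler.
\end{proposition}

\begin{proof}
Choose representatives $\theta_i\to\theta$ by Lemma~\ref{lem:rep}. We prove by
induction on $p$ that for each analytic set $Z\subset X_s$ of dimension $p$ there
is a smooth $f$ with $\theta+\ddc f>0$ near $Z$. The case $p=0$ is clear, and
$Z=X_s$ gives the proposition. By Theorem~\ref{thm:DP}(iii), it suffices to show
that $\theta$ defines a K\"ahler class on each irreducible $Z$.

Take $\mu\colon W\to X$ from Lemma~\ref{lem:spread}. The manifolds $W_{t_i}$ are
K\"ahler and the classes $\mu^*\alpha_i$ are nef. The hypothesis gives
$\int_{W_s}\mu^*\theta^p>0$, so Lemma~\ref{lem:pole} applies. Proper analytic
subsets of $W_s$ have images of dimension less than $p$. By induction,
Lemma~\ref{lem:glue} applies with $\gamma=\mu^*h$. Hence the class of
$\mu^*\theta$ contains a K\"ahler current.

Regularize this current \cite{Dem92}, and add to its potential a small multiple
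of a quasi-psh function with logarithmic poles. We obtain a proper analytic
subset $Z'\subset Z$, containing the singular locus, and a smooth strictly
$\theta$-psh function on $Z\setminus Z'$ tending to $-\infty$ along $Z'$. Let
$f'$ be the function given by induction for $Z'$. The regularized maximum with
$f'-C$, for large $C$, is a smooth strictly $\theta$-psh function on $Z$.
\end{proof}

\section{Extension of the degree two Hodge structure}\label{sec:hodge}

In this section $U$ is a connected component of the K\"ahler locus of a family
$\pi\colon X\to\Delta$, and $E\subset U$ is as in Theorem~\ref{thm:transport}.
Closures and boundaries are taken in $\Delta$. We write
$F^2\subset F^1\subset H^2(M,\C)\otimes\cO_U$ for the Hodge bundles and
$V(\alpha)=\int_M\alpha^n$. Derivatives of classes are taken in the fixed space
$H^2(M,\C)$.

\subsection{An invariant set of K\"ahler classes}

A path with endpoints outside $E$ can be approximated by polygonal paths avoiding
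$E$. The nef cones over $U\setminus E$ therefore extend to closed cones
$\cN_t\subset H^{1,1}(X_t,\R)$, $t\in U$, invariant under all transports.

Let $\cZ$ be the set of classes of nonzero effective cycles of pure positive
dimension in fibers over $U\setminus E$. Each $z\in\cZ$ is effective in every
fiber over $U$. The derivative of a transported class has type $(2,0)+(0,2)$, so
transport preserves $\int_z\alpha^p$, where $p$ is the dimension of $z$. Fix
$t_*\in U\setminus E$ and a K\"ahler class $\alpha_*$ on $X_{t_*}$ with
$V(\alpha_*)=1$. Put
\[
\cA_t=\Bigl\{\alpha\in\cN_t:\int_z\alpha^p\ge\int_z\alpha_*^p
\ \text{ for all }z\in\cZ\Bigr\}.
\]
These sets are nonempty, closed and invariant under transport, and $V\ge1$ on
them. For $t\notin E$ they consist of K\"ahler classes, by
Theorem~\ref{thm:DP}(ii).

Call $s\in\overline U$ \emph{tame} if there are $t_i\to s$ in $U\setminus E$ and
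classes $\alpha_i\in\cA_{t_i}$ of bounded mass. No fiber over $\partial U$ is
K\"ahler, so Proposition~\ref{prop:criterion} gives:
\begin{equation}\label{eq:tame}
\partial U\text{ contains at most countably many tame points.}
\end{equation}

Let $t_0\in U$ and $\alpha\in H^{1,1}(X_{t_0},\R)$. For $t$ near $t_0$, let
$P_t\alpha$ be the transport of $\alpha$ along the segment $[t_0,t]$. Define
\[
\sigma_\alpha=\partial_{\bar t}P_t\alpha\big|_{t_0},\qquad
Q\alpha=-\lap P_t\alpha\big|_{t_0}.
\]
Since $F^1$ is holomorphic and $\nabla^{1,1}P_t\alpha=0$ at $t_0$, we have
$\sigma_\alpha\in H^{2,0}(X_{t_0})$. Let $\tilde\sigma$ be a holomorphic section
of $F^2$ through $\sigma_\alpha$. The section
$\partial_{\bar t}P_t\alpha-\tilde\sigma$ of $F^1$ vanishes at $t_0$, so its
derivative there lies in $F^1$. By Griffiths transversality the same is true of
$\partial_t\tilde\sigma$. Hence the real class $Q\alpha$ lies in $F^1$. Thus $Q$
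is an endomorphism of $H^{1,1}(X_{t_0},\R)$, depending continuously on $t_0$.

\begin{lemma}\label{lem:flow}
We have $e^{\tau Q}\cA_{t_0}\subset\cA_{t_0}$ for $\tau\ge0$. Moreover, for
$z\in\cZ$ of dimension $p$,
\begin{equation}\label{eq:Q}
\int_z\alpha^{p-1}\,Q\alpha
=(p-1)\int_z\sigma_\alpha\,\overline{\sigma_\alpha}\,\alpha^{p-2},
\end{equation}
where the right side is zero if $p=1$.
\end{lemma}

\begin{proof}
Applying $\lap$ to the constant $\int_z(P_t\alpha)^p$ gives \eqref{eq:Q}. Its
right side is nonnegative when $\alpha$ is K\"ahler, because $z$ is effective.

Suppose that $t_0\notin E$ and $\alpha\in\cA_{t_0}$. As long as
$e^{\tau Q}\alpha$ is K\"ahler, its volumes on all $z\in\cZ$ are nondecreasing.
At a first exit time from the K\"ahler cone it would still belong to
$\cA_{t_0}$, and hence be K\"ahler. So it stays in $\cA_{t_0}$. The case
$t_0\in E$ follows by continuity.
\end{proof}

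\subsection{A holomorphic substitute for the mass}

Let $\Omega^{\ge1}_{X/\Delta}$ be the relative de Rham complex with its degree
zero term removed. Its direct images are coherent by Grauert's theorem. Put
$\cF=R^2\pi_*\Omega^{\ge1}_{X/\Delta}$, so that $\cF|_U=F^1$. On a fiber,
$\mathbb H^1(X_s,\Omega^{\ge1})$ is the space $Z_s$ of closed holomorphic
one-forms. The group $\mathbb H^2(X_s,\Omega^{\ge1})$ consists of the closed
forms of type $(2,0)+(1,1)$ modulo differentials of $(1,0)$-forms. The first
assertion below goes back to Catanese \cite{Cat04}.

\begin{lemma}\label{lem:F}
For every $s\in\Delta$ we have $H^1(X_s,\C)=Z_s\oplus\overline{Z_s}$. The sheaf
$\cF$ is locally free, and its fiber at $s$ injects into
$\mathbb H^2(X_s,\Omega^{\ge1})$.
\end{lemma}

\begin{proof}
Pluriharmonic functions on $X_s$ are constant, so $Z_s\oplus\overline{Z_s}$
injects into $H^1(X_s,\C)$. The sheaf
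$\mathcal R=R^1\pi_*\Omega^{\ge1}_{X/\Delta}$ is torsion free, and its rank,
computed over $U$, is $b_1(M)/2$. Multiplication by $t-s$ gives an exact
sequence of stalks
\[
0\to\mathcal R_s/(t-s)\mathcal R_s\to Z_s\to\cF_s
\xrightarrow{\,t-s\,}\cF_s\to\mathbb H^2(X_s,\Omega^{\ge1}).
\]
Since $\dim Z_s\le b_1(M)/2$, the map into $Z_s$ is bijective. All the
assertions follow.
\end{proof}

In particular, $\cF$ injects into $H^2(M,\C)\otimes\cO_\Delta$. We extend $F^1$
to $\Delta$ as the saturation of its image.

Until the end of \S\ref{ss:ineq} we fix a point of $\overline U$, center the
coordinate $t$ at it, and work on a small disc $D$ about it. All constants are
uniform in $t\in U\cap D$.

\begin{proposition}\label{prop:lambda}
There is a holomorphic linear form $\lambda$ on $\cF|_D$ such that, for
$t\in U\cap D$ and $\ell=\re\lambda$:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $|\lambda([\xi])|\le C\int|\xi|\,h^n$ for closed forms $\xi$ of type
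$(2,0)+(1,1)$ on $X_t$;
\item $m(\alpha)\le\ell(\alpha)\le C\,m(\alpha)$ for $\alpha\in\cN_t$.
\end{enumerate}
\end{proposition}

\begin{proof}
The operator $d^*d$ on $(1,0)$-forms of $X_t$ is elliptic, and its kernel $Z_t$
has constant dimension. Its Green operator $G_t$ therefore depends smoothly on
$t$ \cite{KS60}. So does the orthogonal projection $\Pi_t=1-dG_td^*$ on forms of
type $(2,0)+(1,1)$. This projection acts on currents by duality.

Represent a holomorphic frame of $\cF$ by smooth families of closed forms of this
type, and apply $\Pi_t$. We obtain representatives $e_1(t),\dots,e_r(t)$, which
are linearly independent by Lemma~\ref{lem:F}. For a current $\xi$, let
$c(\xi)\in\C^r$ be the coefficient vector of its orthogonal projection to their
span. It is given by pairing with smooth families of test forms. If $t\in U$ and
$\xi$ is a closed form, then $\Pi_t\xi$ lies in this span, and $c(\xi)$ is the
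coordinate vector of $[\xi]$ in the frame.

Let $\mathcal T$ be the compact convex set of closed positive $(1,1)$-currents
$T$ of mass one on $X_0$ such that $\Pi_0T$ lies in the span of the $e_a(0)$. We
claim that $c(T)\ne0$ on $\mathcal T$. Otherwise $\Pi_0T=0$, so $T=d\eta$ for a
$(1,0)$-current $\eta$. As $T$ is real, $\eta-\bar\eta$ is closed.
Lemma~\ref{lem:F} gives $\eta-\bar\eta=\eta_1+\bar\eta_2+df$ with
$\eta_1,\eta_2\in Z_0$ and $f$ a distribution. Then $\eta=\eta_1+\partial f$,
and $T=\bar\partial\partial f$ has mass zero, a contradiction.

Choose a complex linear form on $\C^r$ whose real part is at least $2$ on
$c(\mathcal T)$. It defines $\lambda$. Assertion (i) and the upper bound in (ii)
are immediate for forms and K\"ahler classes. Every weak limit, as $t\to0$, of
K\"ahler forms of mass one lies in $\mathcal T$. After shrinking $D$, this gives
the lower bound for K\"ahler classes. Both bounds pass to $\cN_t$ by continuity.
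\end{proof}

\subsection{A differential inequality}\label{ss:ineq}

Choose a frame $\sigma_1,\dots,\sigma_q$ of the locally free sheaf
$\pi_*\Omega^2_{X/\Delta}$ near $\overline D$. These forms are linearly
independent on each fiber. They are closed over $U$, hence on every fiber. For
$\sigma=\sum s_j\sigma_j(t)$ put $\|\sigma\|=\max|s_j|$. The next lemma uses the
pointwise comparison of norms from \cite[\S5.3]{Li26}.

\begin{lemma}\label{lem:HR}
For $t\in U\cap D$, $\alpha\in\cN_t$ and $\sigma\in H^{2,0}(X_t)$,
\[
V(\alpha)\,\|\sigma\|^2\le C\,m(\alpha)^2\int_M\sigma\,\bar\sigma\,\alpha^{n-2}.
\]
\end{lemma}

\begin{proof}
By continuity we may assume that $\alpha$ is K\"ahler. By \cite{Yau78} it
contains a K\"ahler form $\omega$ with $\omega^n=V(\alpha)h^n/\int h^n$.
Pointwise we have $|\sigma|_h\le|\sigma|_\omega\tr_h\omega$. H\"older's
inequality gives
\[
\|\sigma\|^2\le C\Bigl(\int|\sigma|_h^{2/3}h^n\Bigr)^3
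\le C\int|\sigma|_\omega^2\,h^n\cdot\Bigl(\int\tr_h\omega\;h^n\Bigr)^2 .
\]
Finally, $|\sigma|^2_\omega\,\omega^n$ is a fixed positive multiple of
$\sigma\wedge\bar\sigma\wedge\omega^{n-2}$.
\end{proof}

For $t\in U\cap D$ define
\[
\Phi(t)=\min_{\alpha\in\cA_t}\ \ell(\alpha)\,V(\alpha)^{-1/(2n)}.
\]
By \eqref{eq:norm} we have $1\le V\le Cm^n$ on $\cA_t$, so
\begin{equation}\label{eq:proper}
\ell(\alpha)\,V(\alpha)^{-1/(2n)}\ge C^{-1}m(\alpha)^{1/2}.
\end{equation}
The minimum is therefore attained. Since $P_t$ locally trivializes the sets
$\cA_t$, the function $\Phi$ is positive and continuous. It tends to $+\infty$
at every point of $\partial U\cap D$ that is not tame.

\begin{proposition}\label{prop:super}
There is $C_0>0$ such that, for every $t_0\in U\cap D$, some smooth function $f$
near $t_0$ satisfies
\[
f\ge\Phi,\qquad f(t_0)=\Phi(t_0),\qquad \lap f(t_0)\le C_0\,\Phi(t_0).
\]
\end{proposition}

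\begin{proof}
Let $\alpha$ be a minimizer at $t_0$. Put $\sigma=\sigma_\alpha$ and
$I=\int\sigma\bar\sigma\alpha^{n-2}$, and define
\[
\alpha(t)=P_t\bigl(e^{|t-t_0|^2Q}\alpha\bigr),\qquad
f(t)=\ell(\alpha(t))\,V(\alpha(t))^{-1/(2n)}.
\]
By Lemma~\ref{lem:flow} we have $\alpha(t)\in\cA_t$, so $f\ge\Phi$. The same
lemma gives
\begin{equation}\label{eq:vol}
V(\alpha(t))=V(\alpha)+n(n-1)I\,|t-t_0|^2+O(|t-t_0|^4).
\end{equation}
At $t_0$ we have $\partial_{\bar t}\alpha(t)=\sigma$ and
$\lap\alpha(t)=-Q\alpha+Q\alpha=0$.

Extend $\sigma$ to $\tilde\sigma=\sum s_j\sigma_j$ with constant coefficients.
Since $\lambda$ is holomorphic,
\[
\partial_{\bar t}\bigl(\lambda(\alpha(t))\bigr)
=\lambda(\tilde\sigma)
+\lambda\bigl(\partial_{\bar t}\alpha(t)-\tilde\sigma\bigr).
\]
The argument of the last term vanishes at $t_0$. Hence, at $t_0$,
\[
\lap\bigl(\lambda(\alpha(t))\bigr)
=\sum_js_j\Bigl(\partial_t\bigl(\lambda(\sigma_j)\bigr)
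-\lambda\bigl(\partial_t[\sigma_j]\bigr)\Bigr).
\]
The functions $\lambda(\sigma_j)$ are holomorphic on $D$, and we may assume that
their derivatives are bounded. To represent $\partial_t[\sigma_j]$, lift
$\sigma_j$ to a smooth $(2,0)$-form on $X$, and contract its differential with a
smooth $(1,0)$-lift of $\partial_t$. The result is bounded and has type
$(2,0)+(1,1)$. Proposition~\ref{prop:lambda}(i) now shows that the last display
is at most $C\|\sigma\|$ in absolute value.

Combining this with \eqref{eq:vol}, Lemma~\ref{lem:HR} and $m\le\ell$, we get
\[
\frac{\lap f}{f}(t_0)
\le C\frac{\|\sigma\|}{\ell(\alpha)}-\frac{n-1}{2}\,\frac{I}{V(\alpha)}
\le C\frac{\|\sigma\|}{\ell(\alpha)}
-\frac1C\Bigl(\frac{\|\sigma\|}{\ell(\alpha)}\Bigr)^2\le C_0 .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:pure}
The Hodge decomposition over $U$ extends smoothly to a neighborhood of $0$.
\end{proposition}

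\begin{proof}
We may assume that $0\in\partial U$. We claim that the classes
$\overline{[\sigma_j(0)]}$ are linearly independent modulo $F^1_0$. Granting
this, the $[\sigma_j]$ span a subbundle $F^2\subset F^1$ near $0$, and counting
ranks gives $H^2(M,\C)=F^1\oplus\overline{F^2}$. The required splitting is then
$F^2\oplus(F^1\cap\overline{F^1})\oplus\overline{F^2}$.

Suppose that the claim fails. There are then a nonzero constant combination
$\sigma$ of the $\sigma_j$ and a holomorphic section $\xi$ of $F^1$ with
$\overline{[\sigma]}-\xi=O(|t|)$. For $t\in U\cap D$ and $\alpha\in\cA_t$, the
product $\sigma\xi\alpha^{n-2}$ vanishes for reasons of type. Thus
\[
\int\sigma\bar\sigma\alpha^{n-2}=\int\sigma(\bar\sigma-\xi)\alpha^{n-2}
\le C|t|\,m(\alpha)^{n-2}.
\]
Lemma~\ref{lem:HR} gives $1\le C|t|\,m(\alpha)^n$. By \eqref{eq:proper},
\begin{equation}\label{eq:growth}
\Phi(t)\ge C^{-1}|t|^{-2b},\qquad b=\frac1{4n}.
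\end{equation}

Choose $r>0$ so small that $w=|t|^{-b}-r^{-b}$ satisfies $\lap w\ge C_0w$ for
$0<|t|\le r$. By \eqref{eq:tame} we can list the tame points of
$\partial U\cap D$ as $p_1,p_2,\dots$. The function
$v=\sum_j2^{-j}\log(2/|t-p_j|)$ is nonnegative, superharmonic, and finite almost
everywhere.

For $N>0$ consider the lower semicontinuous function $\Phi+v-Nw$ on
$U\cap\{|t|\le r\}$. It is nonnegative where $|t|=r$. It tends to $+\infty$ at
each point of $\partial U$: at $0$ by \eqref{eq:growth}, at other tame points
because of $v$, and at the remaining points because of $\Phi$. If it takes a
negative value, it therefore has a negative interior minimum at some $t_0\in U$.
Take $f$ from Proposition~\ref{prop:super}. Then $f+v-Nw$ has a local minimum at
$t_0$, whereas
\[
\lap(f-Nw)(t_0)\le C_0(\Phi-Nw)(t_0)<0.
\]
So $f+v-Nw$ is strictly superharmonic near $t_0$, which is impossible. Hence
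$\Phi+v\ge Nw$ for all $N$. This is absurd at a point of $U\cap\{|t|<r\}$ where
$v$ is finite.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}

By Proposition~\ref{prop:pure}, the bundle $H^{1,1}$ and the connection
$\nabla^{1,1}$ extend smoothly to a neighborhood of $\overline U$. Let $\Sigma'$
be the discrete set where $\cF\ne F^1$. Near a point of
$\overline U\setminus\Sigma'$, Proposition~\ref{prop:lambda}(ii) gives
$m(\alpha)\le C|\alpha|$ on $\cN_t$.

Suppose that a ray from $t_*$ first leaves $U$ at a point $s\in\Delta$. The
transport of $\alpha_*$ along the ray stays bounded up to $s$. So $s$ is tame or
belongs to $\Sigma'$. By \eqref{eq:tame}, this happens for at most countably
many rays. It follows that $\overline U=\Delta$, which proves (ii).

Let $a(t)$ be the transport of $\alpha_*$ along $[t_*,t]$. This is a smooth
section of $F^1$ on $\Delta$, and $a(t)\in\cA_t$ for a dense set of parameters
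$t\in U\setminus E$. Center the coordinate at any point of $\Delta$, and take
$\lambda$ from Proposition~\ref{prop:lambda}. For some $N$ the form $t^N\lambda$
is holomorphic on $F^1$. Hence $\ell(a(t))=\re(t^{-N}B(t))$ with $B$ smooth.
This function is nonnegative by density, and is therefore bounded by
Lemma~\ref{lem:phase}. Since $m\le\ell$, we conclude:
\begin{equation}\label{eq:alltame}
\text{every point of $\Delta$ is tame.}
\end{equation}
Now (i) follows from \eqref{eq:tame}, because $\Delta\setminus U=\partial U$.

The classes $a(t)$ have volume one, which gives the first part of (iii). As in
\cite{Li24}, choose the K\"ahler forms by Yau's theorem so that their volume
forms are constant multiples of $h^n$. By \cite[Proposition 2.1]{Bou02}, applied
in relative charts, a weak limit $T$ satisfies $T_{\mathrm{ac}}^n\ge c\,h^n$
with $c>0$. \qed

\section{Limits with nef canonical bundle}

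We now prove the following statement.

\begin{theorem}\label{thm:nef}
Let $X\to\Delta$ be a family and let $t_i\to0$. Suppose that the fibers
$X_i=X_{t_i}$ have nef canonical bundle and carry K\"ahler classes $\alpha_i$ of
volume one and bounded mass. Then $X_0\in\cC$.
\end{theorem}

We pass to subsequences freely. All constants are independent of $i$.

\subsection{Twisted K\"ahler--Einstein metrics}

Choose $\theta_i\in\alpha_i$ by Lemma~\ref{lem:rep}. For $\delta>0$, take
K\"ahler forms $\chi_i=\delta\theta_i+\ddc\psi_i$ with $\sup\psi_i=0$. By
\eqref{eq:skoda} we can fix $\delta$ so small that $\int e^{-2\psi_i}h^n\le C$.
The forms $\kappa_i=-\Ric(h^n)$ are uniformly bounded and represent
$2\pi c_1(K_{X_i})$. Since $K_{X_i}$ is nef, the class of
$\kappa_i+\delta\theta_i$ is K\"ahler and has volume at least $\delta^n$. This
is the only use of nefness. By the Aubin--Yau theorem \cite{Yau78} there are
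K\"ahler forms
\[
\omega_i=\kappa_i+\delta\theta_i+\ddc\varphi_i,\qquad
\omega_i^n=e^{\varphi_i-\psi_i}h^n.
\]
They have bounded masses and volumes, and
$\Ric\omega_i=-\omega_i+\chi_i\ge-\omega_i$. The integral of
$e^{\varphi_i-\sup\varphi_i-\psi_i}h^n$ is bounded above and away from zero, so
$\sup\varphi_i$ is bounded. Hence
\begin{equation}\label{eq:L2}
\bigl\|\omega_i^n/h^n\bigr\|_{L^2(h^n)}\le C.
\end{equation}
The next proof is a variant of an argument of Fu, Guo and Song \cite{FGS20}.

\begin{lemma}\label{lem:diam}
The unit balls of $(X_i,\omega_i)$ have volume bounded away from zero. In
particular, the diameters are bounded.
\end{lemma}

\begin{proof}
Let $v$ be the $\omega_i^n$-volume of a ball $B(x,1)$. The volume of $B(x,2)$ is
at most $Cv$. By \cite[Theorem 6.33]{CC96} there is a smooth cutoff $\zeta$,
equal to one on $B(x,1)$ and supported in $B(x,2)$, with
$|\Delta_{\omega_i}\zeta|\le C$. Solve
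\[
(\omega_i+\ddc u)^n=c\,(\zeta+v)\,\omega_i^n,\qquad\sup(u+\varphi_i)=0.
\]
Integration gives $c\ge(Cv)^{-1}$. Apply \eqref{eq:skoda} to $u+\varphi_i$ and
to $\varphi_i-\sup\varphi_i$. With \eqref{eq:L2}, this gives
$\int e^{b|u|}\omega_i^n\le C$ for a uniform $b>0$. The arithmetic--geometric
mean inequality, integration by parts and Jensen's inequality yield
\[
C^{-1}v^{1-1/n}\le\int\zeta\,(n+\Delta_{\omega_i}u)\,\omega_i^n
\le Cv+C\int_{B(x,2)}|u|\,\omega_i^n\le C'v\,(1+|\log v|).
\]
So $v$ is bounded below. The total volume then bounds the number of disjoint
unit balls.
\end{proof}

Let $Y$ be the limit space of Theorem~\ref{thm:DL}. Compose its local maps with
generic linear projections to $\C^n$, then shrink and rescale. We obtain finitely
many open sets $B\subset Y$ with finite maps $g\colon B\to\B$ onto the unit ball
of $\C^n$, such that the sets $B'=g^{-1}(\frac12\B)$ cover $Y$. Each $g$ is the
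limit of proper holomorphic maps $g_i\colon B_i\to\B$, with $B_i\subset X_i$,
which extend boundedly to neighborhoods of a fixed size. Put
$\beta=\ddc|z|^2$. The Cheng--Yau gradient estimate gives
\begin{equation}\label{eq:grad}
g_i^*\beta\le C\omega_i\quad\text{on }B_i.
\end{equation}

Let $\gamma=\sum_B\zeta_B\,g^*\beta$, where $\zeta_B$ is a cutoff supported in
$B$ and equal to one on $B'$. There are a smooth function $w$ and a Hermitian
form $h_Y$ on $Y$ such that
\begin{equation}\label{eq:w}
C\gamma+\ddc w\ge h_Y.
\end{equation}
Indeed, for $y\in B'$ choose a local embedding $e$ with $e(y)=0$, and a small
neighborhood of $y$ on whose boundary $g\ne g(y)$. For small $\varepsilon>0$, a
regularized maximum of $\varepsilon|e|^2-|g-g(y)|^2$ and $-\varepsilon$ extends
to $Y$ by the constant $-\varepsilon$. Its complex Hessian is at least
$-\gamma$, and equals $\varepsilon\,\ddc|e|^2-g^*\beta$ near $y$. A finite sum
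of these functions gives $w$.

\subsection{A K\"ahler model of the limit space}

\begin{proposition}\label{prop:Y}
The space $Y$ is bimeromorphic to a compact K\"ahler manifold.
\end{proposition}

\begin{proof}
Fix $g\colon B\to\B$, and let $B^\circ$ be the preimage of the complement of its
branch locus. Let $\Omega\Subset B^\circ$ be a small ball in the coordinates
$g$. Let $\Omega_i\subset X_i$ consist of the points close to $\overline\Omega$
that $g_i$ maps into $g(\Omega)$. For large $i$, the map
$p_i=(g|_\Omega)^{-1}\circ g_i\colon\Omega_i\to\Omega$ is proper.

It is also surjective. Near a metrically regular point of $\Omega$, the
manifolds $X_i$ have uniformly bi-H\"older parametrizations by a ball of
$\R^{2n}$ \cite[Appendix 1]{CC97}. Their compositions with $p_i$ converge to a
continuous injection. By degree theory the image of $p_i$ contains an open set,
and being analytic it equals $\Omega$.

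By \eqref{eq:grad}, the closed positive currents $(p_i)_*\omega_i$ have bounded
mass and dominate $C^{-1}g^*\beta$. Take weak limits on a countable cover of the
sets $B^\circ$ by such balls. These limits agree on overlaps, even for different
maps $g$. To see this, let $p_i$ and $p_i'$ come from two charts. In common
coordinates, $p_i-p_i'$ is holomorphic and tends to zero. Its
$\omega_i$-gradient therefore tends to zero locally uniformly. Hence
$|p_i^*\xi-p_i'^*\xi|_{\omega_i}\to0$ uniformly for each test form $\xi$ on the
overlap.

We obtain a closed positive current $T_Y$ on the union of the $B^\circ$. Write
the limit of $(g_i)_*\omega_i$ on $\B$ as $\ddc v$ with $v$ psh. Then
\[
C^{-1}g^*\beta\le T_Y\le\ddc(v\circ g)\quad\text{on }B^\circ.
\]
Let $\mu\colon\tilde Y\to Y$ be a resolution that is an isomorphism over the
smooth locus. By the upper bound, $\mu^*(T_Y|_{B^\circ})$ has locally finite
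mass in $\mu^{-1}(B)$. Its trivial extension is closed by the Skoda--El Mir
theorem. Remove the divisorial parts of these extensions \cite{Siu74}. The
resulting currents charge no nowhere dense analytic set, so they agree on
overlaps. They define a closed positive current on $\tilde Y$ dominating a
positive multiple of $\mu^*\gamma$. By \eqref{eq:w}, some closed current
dominates $\mu^*h_Y$. Thus $\tilde Y$ carries a K\"ahler current, and
Theorem~\ref{thm:DP}(i) applies.
\end{proof}

\subsection{A meromorphic map to the limit space}

Write $d_i$ for the distance of $\omega_i$, and put
$B_i'=g_i^{-1}(\frac12\B)$. Fix $\eta>0$ such that, for large $i$, every
$d_i$-ball of radius $20\eta$ lies in some $B_i'$. The maps $g$ have finite
fibers, and Hausdorff limits of connected sets are connected. This gives the
following property.
\begin{itemize}
\item[$(*)$] For each $\eta'>0$ there is $c>0$ such that, for large $i$, a
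connected subset of $B_i'$ whose image under $g_i$ has diameter at most $2c$ has
$d_i$-diameter less than $\eta'$.
\end{itemize}

\begin{lemma}\label{lem:area}
There is $\varepsilon_0>0$ such that, for large $i$, every holomorphic map
$\phi\colon\Delta\to X_i$ with $\int\phi^*\omega_i<\varepsilon_0$ sends
$\frac12\Delta$ to a set of $d_i$-diameter at most $5\eta$.
\end{lemma}

\begin{proof}
For small $\varepsilon_0$, the length--area inequality gives a circle of radius
in $(\frac12,1)$ whose image $\Gamma$ has length less than $\eta$. Suppose that
$x=\phi(z_0)$ has distance at least $2\eta$ from $\Gamma$, for some $z_0$ inside
the circle. Choose $B_i'\supset B(x,2\eta)$, and take $c$ from $(*)$ with
$\eta'=\eta$. Let $O$ be the component through $z_0$ of
\[
\{z:\ d_i(\phi(z),x)<2\eta,\ |g_i(\phi(z))-g_i(x)|<c\}.
\]
It lies inside the circle, and $\phi(O)\subset B(x,\eta)$ by $(*)$. So
$g_i\circ\phi$ maps $O$ properly into the ball of radius $c$ about $g_i(x)$.
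Lelong's inequality and \eqref{eq:grad} give
$\int\phi^*\omega_i\ge C^{-1}c^2$, which is false for small $\varepsilon_0$.
\end{proof}

Let $T$ be a weak limit on $X_0$ of the forms $\omega_i$.

\begin{proposition}\label{prop:map}
There are a proper analytic subset $A\subset X_0$ and a holomorphic map
$f\colon X_0\setminus A\to Y$ with dense image, such that $f^*h_Y$ has finite
mass.
\end{proposition}

\begin{proof}
Let $A$ be the set where the Lelong number of $T$ is at least a small constant
$\varepsilon_1>0$. It is a proper analytic subset \cite{Siu74}. Work in relative
coordinates about $x\notin A$. For a small radius $r$ and all large $i$,
\[
r^{2-2n}\int_{\{|z-x|<2r\}}\omega_i\wedge\beta^{n-1}\le C_n\varepsilon_1 .
\]
By the Crofton formula, for $|x'-x|<r$ the straight complex discs of radius $r$
centered at $x'$ have average $\omega_i$-area at most $C_n'\varepsilon_1$.
Choose $\varepsilon_1$ so that nine tenths of them have area less than
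$\varepsilon_0$. By Lemma~\ref{lem:area}, $d_i(x',\cdot)\le5\eta$ on nine tenths
of the Euclidean ball of radius $r/2$ about $x'$. For $x'$ in a fixed
neighborhood of $x$, these sets for $x$ and $x'$ intersect. So
$d_i(x,\cdot)\le10\eta$ on that neighborhood, which therefore lies in some
$B_i'$.

On this neighborhood the $g_i$ are bounded holomorphic maps. By Montel's theorem
and $(*)$, the Gromov--Hausdorff approximations $X_i\to Y$ subconverge locally
uniformly on $X_0\setminus A$ to a continuous map $f$, with $g\circ f$
holomorphic. For a local holomorphic function $e$ on $Y$, the continuous function
$e\circ f$ satisfies a monic equation with holomorphic coefficients, since $g$
is finite. Hence $f$ is holomorphic.

By \eqref{eq:grad} we have $f^*\gamma\le CT$. Then \eqref{eq:w} gives
$f^*h_Y\le C'T+\ddc(w\circ f)$. Since $w\circ f$ is bounded, the local psh
potentials of the right side extend across $A$. So $f^*h_Y$ has finite mass.

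Finally, let $y_i\in X_i$ converge to $y\in Y$, and let $\rho>0$. The
$\omega_i^n$-volume of $B(y_i,\rho)$ is bounded below, by Lemma~\ref{lem:diam}
and volume comparison. By \eqref{eq:L2}, so is its $h^n$-volume. These balls
therefore meet a fixed compact subset of $M\setminus A$. A limit point $x$ of
the intersections satisfies $d_Y(f(x),y)\le\rho$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:nef}}

We first extend $f$ across some point of each codimension one component of $A$.
Choose coordinates $(z_1,z')$ at a general point of the component, with
$A=\{z_1=0\}$. For almost every $z'$, the graph of $f(\cdot,z')$ has finite
area. By Bishop's theorem, $f(\cdot,z')$ then extends over $z_1=0$. Hence there
are $r>0$ and a set of parameters $z'$ of positive measure for which the disc
$|z_1|\le r$ is mapped into one fixed chart of $Y$. We take this chart to be a
closed analytic subset of a Euclidean ball.

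Choose a density point in this set of parameters. For all $z'$ near it, $f$ maps
a neighborhood of the circle $|z_1|=r$ into the chart. The negative Laurent
coefficients of $f$ there are holomorphic in $z'$ and vanish on a set of positive
measure. They therefore vanish identically. By the maximum principle and the
identity theorem, the resulting extension takes values in the chart and agrees
with $f$ outside $A$.

Let $\hat Y$ be a K\"ahler model of $Y$, given by Proposition~\ref{prop:Y}. Since
$f$ has dense image, it lifts to a meromorphic map to $\hat Y$.
Theorem~\ref{thm:Siu} extends the lift to a meromorphic map
$X_0\dashrightarrow\hat Y$. Its image is analytic and dense, so the map is
dominant. It is generically finite because $\dim\hat Y=n$. The Stein
factorization of its graph shows that $X_0$ is bimeromorphic to a space finite
over $\hat Y$. Such a space is K\"ahler, and so is a resolution of it. Hence
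$X_0\in\cC$. \qed

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $S=\Delta$, and that $X_b$ is K\"ahler with nef canonical
bundle. We use the notation of Section~\ref{sec:hodge}, with $b\in U$. The
transport of a K\"ahler class on $X_b$ is K\"ahler on nearby fibers, so $\cN_b$
contains the nef cone of $X_b$. The class $c_1(K_{X_t})$ is flat and of type
$(1,1)$, hence invariant under transport. It therefore lies in $\cN_t$ for all
$t\in U$. Thus $K_{X_t}$ is nef for $t\in U\setminus E$, which by
Theorem~\ref{thm:general} is a dense subset of $\Delta$.

By \eqref{eq:alltame}, every $s\in\Delta$ is a limit of parameters in
$U\setminus E$ carrying K\"ahler classes of bounded mass and volume at least
one. After rescaling these classes, Theorem~\ref{thm:nef} gives $X_s\in\cC$.

For general $S$, let $S'$ be the set of parameters whose fiber is K\"ahler with
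nef canonical bundle. If a coordinate ball contains a point of $S'$, apply the
previous case to the complex lines through that point. It shows that all fibers
over the ball lie in $\cC$, and that $S'$ is dense in the ball. Since $S$ is
connected, a chain of overlapping coordinate balls reaches every point of $S$.
\end{proof}

\end{document}
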